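\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1:} }{\hfill$\Box$\medskip}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\tH}{\widetilde H}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\DMon}{\mathrm{DMon}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\ctr}{\mathbin{\lrcorner}}

\begin{document}
\begin{center}
{\Large\bf The derived monodromy of moduli spaces\\ of sheaves on K3 surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
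\end{center}

{\scriptsize\tableofcontents}

\section{Introduction}

Fix a projective K3 surface $S$ and an integer $n\geq 2$. The Hilbert scheme $S^{[n]}$ is the moduli space of stable sheaves with Mukai vector $v=(1,0,1-n)$. Write $\Gamma_v$ for the group of isometries of the Mukai lattice which fix $v$. Markman \cite{M1,M2} constructed a representation $\gamma$ of $\Gamma_v$ on the cohomology ring of $S^{[n]}$. He proved that its twist $\gamma\cdot cov$ by the orientation character takes values in the monodromy group.

The monodromy group of an irreducible holomorphic symplectic manifold $X$ lies in a larger group, introduced by Taelman \cite{Ta}. Deform $X$ to a projective manifold $X_1$, apply the cohomological action of an equivalence $D^b(X_1)\to D^b(X_2)$, and deform $X_2$ back to $X$. The operators so obtained generate the {\em derived monodromy group} $\DMon(X)\subset GL(H^*(X,\QQ))$.

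Our main result, Theorem \ref{thm-main}, determines this group for $S^{[n]}$, and hence for all moduli spaces of sheaves deformation equivalent to it. We enlarge the Mukai lattice to a unimodular lattice of rank $26$ and extend $\gamma$ to the stabilizer $G_v$ of $v$ in its isometry group. We then prove the equality
\[
\DMon(S^{[n]}) \ = \ \{\pm\gamma_g \ : \ g\in G_v,\ cov(g)=1\}
\]
of groups of operators on the whole cohomology. Markman's monodromy operators are the elements which fix both the unit and the class of a point.

The closest earlier results are those of Taelman \cite{Ta}, for $n=2$, and Beckmann \cite{Be}, for all $n$. They concern the action of $\DMon(S^{[n]})$ on a lattice $\Lambda$ of rank $25$, and place its image between $O(\Lambda)$ and the subgroup of orientation preserving isometries acting by $\pm1$ on the discriminant group. The index between these bounds is at least $2$ and is unbounded in $n$. Theorem \ref{thm-main} shows that the lower bound is exact, and it identifies each operator in every cohomological degree.

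We prove two further theorems, for irreducible holomorphic symplectic manifolds of {\em every} deformation type. Theorem \ref{thm-point} says that an equivalence preserving the class of a point acts as a parallel transport operator, up to a shift and a line bundle. It is the main ingredient of Theorem \ref{thm-main}. Theorem \ref{thm-orientation} says that every equivalence preserves the orientation. For K3 surfaces this is Szendr\H{o}i's conjecture, proven by Huybrechts, Macr\`i and Stellari \cite{HMS}, and extended to twisted K3 surfaces by Reinecke \cite{Re}.

The case of a surface illustrates the method. Suppose that an autoequivalence of $D^b(S)$ acts by $(-1)^i$ on $H^{2i}(S)$. Following the idea of \cite{HMS}, deform its kernel to $S'\times S'$, where $S'$ is a K3 surface without curves. We also deform the trivial gerbe on each factor to one of infinite order. Every twisted coherent sheaf on $S'$ then has finite support. This forces the deformed kernel to be supported on the graph of an automorphism of $S'$. No automorphism acts by $-1$ on $H^2(S')$, so we have a contradiction. The gerbe takes the place of the classification of stability conditions used in \cite{HMS}, and it is available in every dimension.

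The theorems are stated in section \ref{sec-statement}. Section \ref{sec-deformations} deforms Fourier--Mukai kernels to non-algebraic twisted manifolds, and section \ref{sec-point} deduces Theorem \ref{thm-point}. In section \ref{sec-proof} we reduce Theorem \ref{thm-main} to Theorem \ref{thm-point} by means of Markman's hyperholomorphic bundles \cite{M6}. Section \ref{sec-orientation} proves Theorem \ref{thm-orientation} by elementary modifications and the Bogomolov inequality. It is independent of sections \ref{sec-deformations}--\ref{sec-proof}.

\section{Statement of the Main Theorem}
\label{sec-statement}

Let $X$ be an irreducible holomorphic symplectic manifold of dimension $2n$, with symplectic form $\sigma$. Set
\[
\tH(X) \ := \ \QQ\alpha\oplus H^2(X,\QQ)\oplus\QQ\beta .
\]
We extend the Beauville--Bogomolov pairing so that $\alpha$ and $\beta$ are isotropic, are orthogonal to $H^2(X)$, and satisfy $(\alpha,\beta)=-1$. A class $\lambda\in H^2(X)$ defines the isometry
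\begin{equation}
\label{eq-exp}
e^\lambda(r\alpha+\mu+s\beta) \ = \ r\alpha+(\mu+r\lambda)+\left(s+(\lambda,\mu)+\tfrac r2(\lambda,\lambda)\right)\beta.
\end{equation}

We recall some results of Looijenga--Lunts and Verbitsky \cite{LL,V}. The Lie algebra $\mathfrak{so}(\tH(X))$ acts faithfully on $H^*(X,\QQ)$, preserving the Mukai pairing, and the isometry (\ref{eq-exp}) acts by cup product with $e^\lambda$. This Lie algebra contains the grading operator. Its complexification contains the operator multiplying $H^{p,q}(X)$ by $p-q$. That element acts by $2$ on $\sigma$, by $-2$ on $\bar\sigma$, and by $0$ on their orthogonal complement in $\tH(X)$. The subring $SH(X)$ generated by $H^2(X,\QQ)$ is an irreducible orthogonal summand of $H^*(X,\QQ)$. It embeds equivariantly in $\mathrm{Sym}^n\tH(X)$, with $1$ and the point class $\pt$ sent to multiples of $\alpha^n$ and $\beta^n$.

Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence between projective irreducible holomorphic symplectic manifolds, and let $\Phi^H$ be the induced isometry of rational cohomology. By Taelman \cite[Theorems A--C]{Ta}, there is a similitude $\phi:\tH(X)\to\tH(Y)$, unique up to a scalar, which maps $H^{2,0}(X)$ to $H^{2,0}(Y)$ and satisfies
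\begin{equation}
\label{eq-LLV}
\Phi^H\circ\zeta\circ(\Phi^H)^{-1} \ = \ \phi\zeta\phi^{-1}
\quad\mbox{for all } \zeta\in\mathfrak{so}(\tH(X)).
\end{equation}
Moreover, $\Phi^H$ maps $SH(X)$ to $SH(Y)$ by a multiple of $\mathrm{Sym}^n\phi$.

Now take $X=S^{[n]}$, $n\geq 2$. Mukai's homomorphism identifies $V:=H^2(S^{[n]},\ZZ)$ with $v^\perp\subset H^*(S,\ZZ)$. Thus $V=H^2(S,\ZZ)\oplus\ZZ\delta$, where $\delta=(1,0,n-1)$. Let $D$ act by $(-1)^i$ on $H^{2i}(S^{[n]})$. For an isometry $g$ of a lattice, $cov(g)=\pm1$ records its effect on the orientation of the maximal positive definite subspaces. For $g\in\Gamma_v$, set $mon(g):=\gamma_g$ if $cov(g)=1$, and $mon(g):=D\gamma_g$ otherwise. This is the representation $\gamma\cdot cov$. We use the following results of Markman.

\begin{itemize}
\item[(M1)] The representation $\gamma$ extends to an algebraic representation of $O(V_\QQ)$ by graded ring automorphisms. It is the standard representation on $H^2$, and its differential is the action of $\mathfrak{so}(V_\QQ)\subset\mathfrak{so}(\tH(S^{[n]}))$. See \cite[Lemma 4.13]{M1} and \cite[Section 2]{Ob}.
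\item[(M2)] The monodromy group $\Mon(S^{[n]})$ equals $mon(\Gamma_v)$ and acts faithfully on $H^2$. See \cite{M1,M2,M3} and \cite[Lemma 2.1]{M5}.
\end{itemize}

Put $U:=\ZZ\alpha\oplus\ZZ\beta$. As $S^{[n]}$ has no odd cohomology, the action of the Lie algebra integrates to $SO(\tH(S^{[n]}))$. By (M1), it extends uniquely to a representation of $O(\tH(S^{[n]}))$ in which $id_U\oplus g$ acts by $\gamma_g$. We denote this extension by $\gamma$ as well. The element $-id_U\oplus id_V$ acts by $(-1)^nD$.

Formula (\ref{eq-exp}) also makes sense with the Mukai lattice in place of $H^2$. Set
\[
L \ := \ e^{v/2}\left(U\oplus H^*(S,\ZZ)\right).
\]
This is an even unimodular lattice of signature $(5,21)$, and it contains $v$. The classes $(v\pm\delta)/2$ are integral, so the orthogonal complement of $v$ in $L$ is
\[
\Lambda \ = \ e^{\pm\delta/2}(U\oplus V) \ \subset \ \tH(S^{[n]}).
\]
This is Beckmann's lattice. Let $G_v$ be the stabilizer of $v$ in $O(L)$, and let $G_v^+\subset G_v$ be the kernel of $cov$. Restriction identifies $G_v$ with the group of isometries of $\Lambda$ acting trivially on $\Lambda^*/\Lambda$. We obtain the representation
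\[
\gamma \ : \ G_v \ \longrightarrow \ GL(H^*(S^{[n]},\QQ)).
\]
The subgroup of $G_v$ fixing $\alpha$ and $\beta$ is $\Gamma_v$. The group $G_v$ also contains $-id_U\oplus id$, which reverses the orientation. Hence, for $g\in\Gamma_v$,
\begin{equation}
\label{eq-mon}
mon(g)=\pm\gamma_{\tilde g},\quad\mbox{where}\quad
\tilde g:=cov(g)\,id_U\oplus g \ \in \ G_v^+.
\end{equation}

A {\em marking} of a manifold $X$ of $K3^{[n]}$-type is a parallel transport operator $H^*(X,\QQ)\to H^*(S^{[n]},\QQ)$. We use markings to identify these spaces.

\begin{thm}
\label{thm-main}
Let $n\geq 2$.
\begin{enumerate}
\item
Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence between marked projective manifolds of $K3^{[n]}$-type. Then $\Phi^H=\pm\gamma_g$ for some $g\in G_v$ which maps $H^{2,0}(X)$ to $H^{2,0}(Y)$ and satisfies $cov(g)=1$. For a contravariant equivalence the same holds with $cov(g)=-1$.
\item
$\DMon(S^{[n]})=\{\pm\gamma_g : g\in G_v^+\}$. For $n\geq3$ this group is isomorphic to $\{\pm1\}\times G_v^+$.
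\item
The subgroup of $\DMon(S^{[n]})$ fixing the classes $1$ and $\pt$ is the image of $\Gamma_v$ under $\gamma\cdot cov$.
\end{enumerate}
\end{thm}

If $\gamma_g=\pm1$, then $g$ centralizes the Lie algebra, so $g=\pm1$ on $\Lambda$. The isometry $-1$ of $\Lambda$ belongs to $G_v$ only for $n=2$. In that case it lies in $G_v^+$ and acts by a scalar, as the cohomology is irreducible. Consequently $\pm\gamma_g$ determines $cov(g)$. In particular, $D$ is not a derived monodromy operator.

Beckmann \cite[Section 9]{Be} showed that, if $\mathrm{Pic}(S)$ contains a hyperbolic plane, then every Hodge isometry in $G_v^+$ is the isometry $\phi$ of an autoequivalence of $D^b(S^{[n]})$. Combining this with the theorem gives the following.

\begin{cor}
If $\mathrm{Pic}(S)$ contains a hyperbolic plane, then the image of $\mathrm{Aut}\,D^b(S^{[n]})$ in $GL(H^*(S^{[n]},\QQ))$ consists exactly of the operators $\pm\gamma_g$, where $g\in G_v^+$ is a Hodge isometry.
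\end{cor}

In the next two theorems, $\Phi:D^b(X)\to D^b(Y)$ is an equivalence between arbitrary projective irreducible holomorphic symplectic manifolds. They need not be deformation equivalent.

\begin{thm}
\label{thm-point}
If $\Phi^H(\pt)$ is a multiple of $\pt$, then $\Phi^H=\pm e^\ell\circ f$, where $\ell$ is the class of a line bundle on $Y$ and $f:H^*(X,\QQ)\to H^*(Y,\QQ)$ is a parallel transport operator preserving the Hodge structures. In particular, $X$ and $Y$ are birational.
\end{thm}

Orient the maximal positive subspaces of $\tH(X)_\RR$ by the basis $\mathrm{Re}\,\sigma$, $\mathrm{Im}\,\sigma$, $\alpha-\beta$, $\omega$, where $\omega$ is a K\"ahler class. Scalars preserve this orientation.

\begin{thm}
\label{thm-orientation}
The similitude $\phi:\tH(X)\to\tH(Y)$ associated to $\Phi$ preserves the orientation.
\end{thm}

\section{Deformations of Fourier--Mukai kernels}
\label{sec-deformations}

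We need to deform a kernel to manifolds which are not projective, with gerbes which are not torsion. Section \ref{sec-twisted} recalls a description of twisted complexes suited to this purpose. Section \ref{sec-semiregular} proves a semiregularity theorem for them, and section \ref{sec-kernel} applies it to kernels.

\subsection{Review of twisted complexes}
\label{sec-twisted}

Let $Z$ be a compact K\"ahler manifold and $B$ a closed real $2$-form. A {\em $B$-twisted complex} is a pair $P=(E,A)$ of the following kind. The term $E=\oplus E^j$ is a bounded graded smooth complex vector bundle. The term $A$ is an operator of total degree $1$ on $\Omega^{0,\bullet}(E)$, which satisfies the Leibniz rule with respect to $\bar\partial$ and the equation
\[
A^2 \ = \ -2\pi i\,B^{0,2}.
\]
Write locally $B^{0,2}=\bar\partial\eta$. Then $A+2\pi i\eta$ has square zero, and it is locally isomorphic to the Dolbeault complex of a bounded complex of holomorphic vector bundles \cite{Bl,BSW}. These local complexes glue to a perfect complex twisted by the image of $B^{0,2}$ in $H^2(Z,\OO^*)$. Its cohomology sheaves are twisted coherent sheaves. Its support is the analytic set where the component $A_0:E^\bullet\to E^{\bullet+1}$ of $A$ fails to be exact. The elliptic complex $(\Omega^{0,\bullet}(\End E),[A,\cdot])$ computes $\Ext^*(P,P)$. The Mukai vector of $P$ is $v(P):=ch(E)\sqrt{td_Z}$, where $ch(E)=\sum(-1)^jch(E^j)$.

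Suppose that $Z$ is projective and the class of $B$ is rational. Every object of the twisted derived category $D^b(Z,B)$ has a finite locally free resolution, and so is of the above form. The converse holds by GAGA. A Fourier--Mukai functor $\Phi:D^b(X,B)\to D^b(Y,B')$ has a $(B'-B)$-twisted kernel, whose Mukai vector defines $\Phi^H$. This construction respects composition, and equivalences give isometries \cite{HS}. Adding a class of type $(1,1)$ to $B$ changes neither the category nor the Mukai vectors. Tensoring with a smooth line bundle of class $\ell$ identifies $D^b(X,B)$ with $D^b(X,B+\ell)$ and acts by $e^\ell$.

Extend $A$ to forms of all types. Let $\nabla$ be a connection on $E$ preserving the grading. The form $[A,\nabla^{1,0}]+2\pi iB^{1,1}$ is $[A,\cdot]$-closed, and represents the Atiyah class $at\in\Ext^1(P,P\otimes\Omega^1_Z)$. We call $P$ {\em semiregular} if the map
\[
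\Ext^2(P,P)\longrightarrow\bigoplus_p H^{p+2}(Z,\Omega^p_Z),\qquad
\theta\mapsto \str(\theta\, e^{-at})
\]
is injective, where $\str$ is the supertrace.

\subsection{Semiregular twisted complexes}
\label{sec-semiregular}

The next proposition is a version of the theorem of Buchweitz and Flenner \cite{BF}. Pridham \cite{Pr} and Perry \cite{Pe} treat complexes in the infinitesimal and algebraic settings. We prove the analytic version by Kuranishi's method.

\begin{prop}
\label{prop-semiregular}
Let $Z_b$, for $b$ near $0\in\RR^k$, be a smooth family of K\"ahler structures on a compact manifold, and let $B_b$ be a smooth family of closed real $2$-forms. Let $P=(E,A)$ be a semiregular $B_0$-twisted complex on $Z_0$. For every sufficiently small $b$ such that
\begin{equation}
\label{eq-Hodge}
e^{-B_b}ch(E) \ \in \ \oplus_p H^{p,p}(Z_b),
\end{equation}
there is a $B_b$-twisted complex $(E,A_b)$ on $Z_b$. The coefficients of $A_b$ converge to those of $A$ in the $C^1$ topology as $b\to0$.
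\end{prop}

\begin{proof}
{\bf Step I:} (The Kuranishi equation.) Identify the bundles of $(0,q)$-forms of $Z_b$ and $Z_0$ by projection. Let $\mathfrak a^m$ be the part of total degree $m$ in $\Omega^{0,\bullet}(\End E)$. Set $d:=[A,\cdot]$, and let $d^*$ be its adjoint for fixed hermitian metrics. Write $A=\nabla^{0,1}+a_0$. For $a\in\mathfrak a^1$, set
\[
A_{b,a}:=\nabla^{0,1}_b+a_0+a,\qquad
\Theta(b,a):=A_{b,a}^2+2\pi iB_b^{0,2}\ \in\ \mathfrak a^2 .
\]
Consider the equation $d^*\Theta(b,a)=0$, for $a\in\mathrm{Im}(d^*)$. Its linearization at $(0,0)$ is $d^*d$, which is an isomorphism from the $C^{2,\epsilon}$ completion of $\mathrm{Im}(d^*)$ to its $C^{0,\epsilon}$ completion. The implicit function theorem gives a solution $a(b)$ tending to $0$ in $C^{2,\epsilon}$. It is smooth, since it solves the elliptic equation $d^*\Theta(b,a)+dd^*a=0$. Set $A_b:=A_{b,a(b)}$ and $\Theta_b:=\Theta(b,a(b))$. We must show that $\Theta_b=0$.

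Since $B_b$ is closed, the Bianchi identity reads $[A_b,\Theta_b]=0$. The operator $[A_b,\cdot]-d$ has order one, and its coefficients tend to zero. Let $\mathsf h$ be the projection onto the harmonic elements for $d$. In the Sobolev norm $\|\cdot\|_1$, the elliptic estimate gives
\begin{equation}
\label{eq-almost-harmonic}
\|\Theta_b-\mathsf h\Theta_b\|_1 \ \leq \ C\left(\|d\Theta_b\|_{L^2}+\|d^*\Theta_b\|_{L^2}\right) \ = \ o(1)\,\|\Theta_b\|_1 .
\end{equation}

{\bf Step II:} (Chern--Weil theory.) Let $\mathbb A_b:=\nabla+a_0+a(b)$, a superconnection on $E$. Assign the weight $q+j-p$ to forms of type $(p,q)$ on $Z_b$ with values in $\End^jE$. Then
\[
\mathbb A_b^2+2\pi iB_b \ = \ \Theta_b+R_b+\Theta_b',
\]
with terms of weights $2$, $0$ and $-2$. These terms depend continuously on $b$ in the uniform norm, and $R_0$ represents $at$. By Quillen \cite{Q}, the form $\str\exp(-\mathbb A_b^2-2\pi iB_b)$ is closed and represents $e^{-B_b}ch(E)$, up to the factor $(2\pi i)^m$ in degree $2m$.

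The supertrace vanishes on $\End^jE$ for $j\neq0$. The sum of the components of types $(p,p+2)$ of this form is therefore its part of weight $2$. Pointwise, that part equals
\[
-\str(\Theta_b\,e^{-R_b})+O(|\Theta_b|^2).
\]
Let $\Pi_b$ be the harmonic projection on the differential forms of $Z_b$. It depends continuously on $b$, and it preserves types since $Z_b$ is K\"ahler. Condition (\ref{eq-Hodge}) thus implies
\begin{equation}
\label{eq-quadratic}
\Pi_b\,\str(\Theta_b\,e^{-R_b}) \ = \ O(\|\Theta_b\|_{L^2}^2).
\end{equation}

{\bf Step III:} Suppose that $\Theta_b\neq0$ for a sequence $b\to0$ satisfying (\ref{eq-Hodge}). By (\ref{eq-almost-harmonic}), a subsequence of $\Theta_b/\|\Theta_b\|_1$ converges to a non-zero harmonic element $\theta\in\Ext^2(P,P)$. Divide (\ref{eq-quadratic}) by $\|\Theta_b\|_1$ and pass to the limit. We get $\Pi_0\,\str(\theta e^{-R_0})=0$, which contradicts semiregularity.
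\end{proof}

\subsection{The kernel of an equivalence}
\label{sec-kernel}

Let $X$ and $Y$ be projective irreducible holomorphic symplectic manifolds of dimension $2n$. Let $\Phi:D^b(X,B)\to D^b(Y,B')$ be a Fourier--Mukai equivalence with kernel $P=(E,A)$. Denote by $P_x$ the restriction of $P$ to $\{x\}\times Y$.

\begin{lem}
\label{lem-kernel}
The kernel $P$ is semiregular.
\end{lem}

\begin{proof}
Contraction with the powers of $at$ defines a morphism
\[
\oplus_p\wedge^pT_X[-p] \ \longrightarrow \ Rp_{X*}R\mathcal Hom(P,P).
\]
On the derived fiber at $x$, it is given by the Yoneda powers of the Kodaira--Spencer map $T_xX\to\Ext^1(P_x,P_x)$. The functor $\Phi$ identifies the algebra $\Ext^*(P_x,P_x)$ with $\Ext^*(\OO_x,\OO_x)=\wedge^*T_xX$, compatibly with the Kodaira--Spencer map \cite{Br}. Our morphism is thus an isomorphism. Hence $\Ext^*(P,P)$ is spanned by the classes $u\ctr at^p$, with $u\in H^*(X,\wedge^pT_X)$.

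If $\theta$ lies in the kernel of the semiregularity map, then
\[
\str(\theta\cdot(u\ctr at^p))=\pm u\ctr\str(\theta\, at^p)=0
\]
for all $u$ and $p$. The canonical bundle of $X\times Y$ is trivial, so $\theta=0$ by Serre duality.
\end{proof}

The {\em period} of $(X,B)$ is the line spanned by $e^B\sigma$ in $\tH(X)_\CC$. We call $\Phi$ {\em compatible} if there is a similitude $\phi$ which satisfies (\ref{eq-LLV}) and maps the period of $(X,B)$ to that of $(Y,B')$. Untwisted equivalences are compatible, and so are compositions and inverses of compatible ones.

\begin{prop}
\label{prop-deform}
Assume that $\Phi$ is compatible. Let $(X_b,B_b)$ and $(Y_b,B'_b)$ be sufficiently small deformations of $(X,B)$ and $(Y,B')$, with $B_b$ and $B_b'$ real, whose periods correspond under $\phi$. Then there is a $(B'_b-B_b)$-twisted complex $P_b=(E,A_b)$ on $X_b\times Y_b$ with the following properties.
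\begin{enumerate}
\item
The restriction $Q$ of $P_b$ to any slice $\{x\}\times Y_b$ or $X_b\times\{y\}$ satisfies $\dim\Hom(Q,Q)\leq1$.
\item
If $X_b$ and $Y_b$ are projective and all four $B$-fields vanish, then $P_b$ is the kernel of an equivalence $\Phi_b$, and $\Phi_b^H=\Phi^H$.
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{eq-LLV}), the operator $e^{-B'_b}\Phi^He^{B_b}$ intertwines the gradings by $p-q$ on the cohomologies of $X_b$ and $Y_b$. This is condition (\ref{eq-Hodge}). So $P_b$ exists, by Proposition \ref{prop-semiregular} and Lemma \ref{lem-kernel}. The dimensions of the cohomology groups of elliptic complexes are upper semicontinuous, and $X$ and $Y$ are compact. Part 1 follows.

For part 2, fix an open neighborhood $\mathcal N$ of the diagonal in $X\times X$ with contractible slices. By semicontinuity, for small $b$, we have $\Ext^i(P_{b,x},P_{b,x'})=0$ whenever $i\notin[0,2n]$ or $(x,x')\notin\mathcal N$. Let $K$ be the image of $P_{b,x}$ under the left adjoint of $\Phi_b$, so that
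\[
\Ext^i(K,\OO_{x'})=\Ext^i(P_{b,x},P_{b,x'}).
\]
The support of $K$ is a projective variety contained in a contractible open set, hence is finite. The vanishing for $i<0$ shows that $K$ has no cohomology sheaves in positive degrees. The vanishing for $i>2n$ and Serre duality exclude negative degrees. So $K$ is a sheaf of finite length.

The operator $\Phi_b^H=\Phi^H$ is an isometry, so this length is
\[
\chi(K,\OO_{X_b})=\chi(\Phi_b\OO_x,\Phi_b\OO_{X_b})=1.
\]
As $\Hom(K,\OO_x)\neq0$, we get $K\cong\OO_x$. The criterion of Bondal--Orlov and Bridgeland \cite{Br} now shows that $\Phi_b$ is an equivalence.
\end{proof}

\section{Equivalences which preserve the class of a point}
\label{sec-point}

We prove Theorem \ref{thm-point} in the twisted form needed in section \ref{sec-proof}.

\begin{thm}
\label{thm-point-twisted}
Let $\Phi:D^b(X,B)\to D^b(Y,B')$ be a compatible equivalence with $\phi(\beta)\in\QQ\beta$. Then $\Phi^H=\pm e^\ell\circ f$, where $\ell\in H^2(Y,\ZZ)$ and $f$ is a parallel transport operator.
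\end{thm}

The proof rests on the following lemma.

\begin{lem}
\label{lem-finite}
Let $Y$ be an irreducible holomorphic symplectic manifold with $\mathrm{Pic}(Y)=0$. There is a countable set $\Sigma\subset H^2(Y,\OO_Y)$ such that, if $[B^{0,2}]\notin\Sigma$, then every $B$-twisted complex on $Y$ has finite support.
\end{lem}

\begin{proof}
Fix a K\"ahler class $\omega$ and write $[B^{0,2}]=z\bar\sigma$. Let $W$ be an irreducible component, of dimension $m>0$, of the support of a twisted coherent sheaf $F$. Let $\pi:\widetilde W\to W$ be a resolution by a compact K\"ahler manifold.

We claim that $\pi^*\sigma\neq0$. Otherwise the orthogonal complement of the kernel of $\pi^*$ on $H^2(Y,\QQ)$ would consist of $(1,1)$-classes, and so would vanish. This would give $\pi^*\omega=0$, which is absurd. It follows that $m\geq2$ and $\int_W\sigma\bar\sigma\omega^{m-2}\neq0$.

The sheaf $\pi^*F$ has positive rank $r$. Its determinant is a line bundle twisted by the $r$-th power of the gerbe, so that power is trivial on $\widetilde W$. By the exponential sequence, $rz\pi^*\bar\sigma$ is the $(0,2)$-part of an integral class $u$. Therefore
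\[
rz\int_W\sigma\bar\sigma\omega^{m-2} \ = \ \int_Y\pi_*(u)\,\sigma\omega^{m-2}.
\]
Thus $z$ is determined by $r$ and by the integral classes $[W]$ and $\pi_*u$ on $Y$. There are only countably many of these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-point-twisted}]
{\bf Step I:} (Choice of a deformation.) Write $\phi=e^\ell\phi_0$, where $\ell\in H^2(Y,\QQ)$ and $\phi_0$ preserves the three summands of $\tH$. By (\ref{eq-LLV}), the operator $e^{-\ell}\Phi^H$ preserves degrees. In particular, $\Phi^H(1)$ is a multiple of $e^\ell$.

There is a non-zero multiple $\psi$ of $\phi_0|_{H^2(X)}$ such that $\phi\, e^\lambda=e^{\ell+\psi(\lambda)}\phi_0$ for all $\lambda$. Since $\phi$ matches the periods, $\psi$ maps $H^{2,0}(X)$ to $H^{2,0}(Y)$, and $B'-\ell-\psi(B)$ has type $(1,1)$. We may thus assume that $B'=\ell+\psi(B)$.

The local Torelli theorem provides arbitrarily small deformations $X_b$ and $Y_b$, with trivial Picard groups, whose symplectic forms correspond under $\psi$. Choose a very general real class $B_b$ near $B$, and set $B_b':=\ell+\psi(B_b)$. The periods of $(X_b,B_b)$ and $(Y_b,B'_b)$ correspond under $\phi$, and Lemma \ref{lem-finite} applies to $(X_b,-B_b)$ and to $(Y_b,B_b')$. Let $P_b=(E,A_b)$ be given by Proposition \ref{prop-deform}, and let $W\subset X_b\times Y_b$ be its support.

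{\bf Step II:} ($W$ is a graph.) Let $Q$ be the restriction of $P_b$ to a slice. Its support is the intersection of $W$ with the slice. This set is finite by the lemma. It is non-empty, because $\Phi^H$ is invertible and so $ch(Q)\neq0$.

The complex $R\mathcal Hom(Q,Q)$ has finite support, so $\Hom(Q,Q)$ is the direct sum of its local contributions. The identity gives a non-zero contribution at each point of the support. By part 1 of Proposition \ref{prop-deform}, the support is a single point. Hence the analytic set $W$ projects bijectively onto both factors. It is therefore the graph of an isomorphism $j:X_b\to Y_b$.

{\bf Step III:} The complex of smooth bundles underlying $P_b$ is exact outside $W$. By the Thom isomorphism, the class of $E$ in topological K-theory is the push-forward of a class $u\in K(W)\cong K(X_b)$. The normal bundle of $W$ is $T_{X_b}$. By Riemann--Roch, $v(P_b)$ is the push-forward of $ch(u)$. Consequently
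\[
\Phi^H(x) \ = \ f(ch(u)\cup x),
\]
where $f$ is the parallel transport operator from $X$ to $X_b$, followed by $j_*$ and by parallel transport from $Y_b$ to $Y$. Taking $x=1$ gives $f(ch(u))=\mathrm{rank}(u)\,e^\ell$. Hence $\Phi^H=\mathrm{rank}(u)\,e^\ell f$. Since $\Phi^H$ is an isometry, the rank is $\pm1$. Finally, $\ell=\pm f(c_1(u))$ is integral.
\end{proof}

In the untwisted case $\ell$ has type $(1,1)$, and so $f$ preserves the Hodge structures. The manifolds are then birational, by Verbitsky's Torelli theorem in the form \cite[Theorem 1.3]{M4}. This proves Theorem \ref{thm-point}.

\section{The derived monodromy group of the Hilbert scheme}
\label{sec-proof}

To apply Theorem \ref{thm-point-twisted} to an arbitrary equivalence, we must move the isotropic vector $\phi^{-1}(\beta)$ back to $\beta$ by equivalences whose action is known. Section \ref{sec-hyperholomorphic} provides such equivalences for special pairs of isotropic vectors. Section \ref{sec-chains} connects any two vectors by a chain of these pairs, provided the Picard number is maximal.

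A {\em twisted marked variety} is a marked projective manifold $X$ of $K3^{[n]}$-type together with a class $B\in V_\QQ$. We say that $g\in G_v^+$ {\em is realized on} $(X,B)$ if there is a Fourier--Mukai equivalence from $D^b(X,B)$ to the derived category of some twisted marked variety, which acts by $\pm\gamma_g$. Such an equivalence is compatible, with $\phi=g$.

\begin{lem}
\label{lem-stabilizer}
Let $k\in G_v^+$ satisfy $k(\beta)=\pm\beta$. Then $k=e^\ell\tilde g$ for some $\ell\in V$ and $g\in\Gamma_v$, in the notation of (\ref{eq-mon}). The operator $\gamma_k$ belongs to $\DMon(S^{[n]})$, and $k$ is realized on every twisted marked variety.
\end{lem}

\begin{proof}
The quotient $(L\cap\beta^\perp)/\ZZ\beta$ is the Mukai lattice, and $k$ induces on it an element $g\in\Gamma_v$. Hence $k=e^\ell(\pm id_U\oplus g)$ for a rational class $\ell$. The sign is $cov(g)$, since $cov(k)=1$. The isometry $e^\ell$ preserves $L$ and fixes $v$, so $\ell\in V$.

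The element $\tilde g$ is realized by a change of marking, and $e^\ell$ by replacing $B$ with $B+\ell$. The class $\ell$ is that of a line bundle on some marked projective manifold, so cup product with $e^\ell$ lies in $\DMon(S^{[n]})$. So does $-1$, the action of the shift.
\end{proof}

\subsection{Hyperholomorphic kernels}
\label{sec-hyperholomorphic}

A {\em cusp} is an isotropic vector $e\in\Lambda$ with $(e,\Lambda)=\ZZ$. The vector $\beta$ is a cusp. Two isotropic vectors $e,e'\in\Lambda$ form a {\em good pair} if $|(e,e')|\geq2$ and the map $\Lambda\to\ZZ^2$ given by pairing with $e$ and $e'$ is surjective. The surjectivity means that $v$, $e$ and $e'$ span a primitive sublattice of $L$.

\begin{prop}
\label{prop-good}
Let $\beta$ and $e$ form a good pair. There is $g\in G_v^+$ with $g(e)=\pm\beta$ and $\gamma_g\in\DMon(S^{[n]})$, which is realized on every twisted marked variety whose period is orthogonal to $e$.
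\end{prop}

\begin{proof}
{\bf Step I:} (An example.) Set $r:=|(\beta,e)|$. After deforming $S$, we may assume that $\mathrm{Pic}(S)$ is generated by an ample class $h$ with $(h,h)=2r$. Then $h$ is very ample. Let $T$ be the spherical twist in $\OO_S$. The functor $T\circ(\otimes\OO_S(h))\circ T[-2]$ sends $\OO_x$ to the kernel of the evaluation map
\[
H^0(I_x(h))\otimes\OO_S\longrightarrow I_x(h).
\]
This kernel is a vector bundle with Mukai vector $(r,-h,1)$. It is slope stable, since it is a subsheaf of a trivial bundle, has no sections, and $h$ generates $\mathrm{Pic}(S)$. Thus $S$ is the moduli space of stable sheaves with this Mukai vector, and the kernel of our functor is a universal bundle $\mathcal U$.

Let $\Psi\mapsto\Psi^{[n]}$ be Ploog's homomorphism from $\mathrm{Aut}\,D^b(S)$ to $\mathrm{Aut}\,D^b(S^{[n]})$ \cite{Pl}. The equivalence $\Phi_{\mathcal U}^{[n]}$ has a locally free kernel $\mathcal U^{[n]}$ \cite[Lemma 7.1]{M6}. By \cite[Theorem 7.4]{Be}, the similitude of $T^{[n]}$ is the reflection $s$ in the vector $e^{-\delta/2}(\alpha+\beta)\in\Lambda$ of square $-2$.

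The square of $T^{[n]}$ thus has trivial similitude. By Theorem \ref{thm-point} it acts, up to sign, by a monodromy operator which is trivial on $H^2$. By (M2), it acts by $\pm1$. The functor $(\otimes\OO_S(h))^{[n]}$ acts by $e^h$. Equation (\ref{eq-LLV}) now shows that $\Phi_{\mathcal U}^{[n]}$ acts on the whole cohomology by $\pm\gamma_{g_r}$, where
\[
g_r:=s\,e^h s^{-1}\in G_v^+,\qquad g_r^{-1}(\beta)=e^{-\delta/2}(r\alpha+h+\beta).
\]
In particular, $\gamma_{g_r}\in\DMon(S^{[n]})$. The vectors $\beta$ and $g_r^{-1}(\beta)$ form a good pair, with pairing $-r$.

{\bf Step II:} (Its deformations.) Write $c_1(\mathcal U^{[n]})/\mathrm{rank}(\mathcal U^{[n]})=p_2^*B_1-p_1^*B_0$. We use the following theorem of Markman \cite[Lemma 5.7 and Theorem 8.4]{M6} and Kapustka--Kapustka \cite[Theorem 2.3]{KK}, in the form given in \cite[Section 1]{MSYZ}.

{\em For every marked projective $X$ there is a marked projective $X'$ such that $\mathcal U^{[n]}$ deforms, as a projective bundle and compatibly with the markings, to a $(B_1-B_0)$-twisted vector bundle on $X\times X'$. The latter is the kernel of an equivalence $D^b(X,B_0)\to D^b(X',B_1)$.}

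The markings in these references are those of $H^2$, which determine ours by (M2). The underlying smooth bundle is unchanged, so the equivalence acts by $\pm\gamma_{g_r}$. Now $g_r^{-1}(\beta)$ is a multiple of $e^{B_0}\alpha$, and
\[
(e^B\sigma,e^{B_0}\alpha)=(B_0-B,\sigma).
\]
So if the period of $(X,B)$ is orthogonal to $g_r^{-1}(\beta)$, then $B-B_0$ has type $(1,1)$, and $g_r$ is realized on $(X,B)$.

{\bf Step III:} After changing the sign of $e$, the triples $(v,\beta,e)$ and $(v,\beta,g_r^{-1}\beta)$ have the same non-degenerate Gram matrix. Both span primitive sublattices of $L$. By \cite[Theorem 1.14.4]{Ni}, an isometry $k$ of $L$ maps the first to the second. The orthogonal complement of the second contains a hyperbolic plane. Composing with $-1$ on this plane, if necessary, we get $k\in G_v^+$. By Lemma \ref{lem-stabilizer}, $g:=g_rk$ has the required properties.
\end{proof}

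\subsection{Chains of cusps}
\label{sec-chains}

\begin{prop}
\label{prop-chain}
Let $e$ be a cusp, and let $\Pi\subset\Lambda_\QQ$ be a positive definite plane orthogonal to $\beta$ and $e$. There is $g\in G_v^+$ with $g(e)=\pm\beta$ and $\gamma_g\in\DMon(S^{[n]})$, which is realized on every twisted marked variety with period in $\Pi_\CC$.
\end{prop}

\begin{proof}
We may assume that $e\neq\pm\beta$. Set $N:=\Lambda\cap\Pi^\perp$. It suffices to find a chain $\beta=e_0,e_1,\dots,e_m=e$ in $N$ whose consecutive members form good pairs. Indeed, apply Proposition \ref{prop-good} to $e_1$, transport $\Pi$ and the rest of the chain by the resulting isometry, and repeat.

Let $J\subset N_\QQ$ be a plane of signature $(1,1)$. The lattice $N\cap J^\perp$ has signature $(1,20)$. It is the orthogonal complement of a sublattice of rank $5$ in $L$, so its discriminant group has at most five generators. By \cite[Corollary 1.13.5]{Ni}, it contains isotropic vectors $u,u'$ with $(u,u')=1$. For $x\in N\cap J$, set
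\[
w(x) \ := \ x+u-\tfrac12(x,x)\,u'.
\]
This vector is isotropic and $(w(x),u')=1$. Hence it forms a good pair with every cusp $e'\in J$ such that $|(e',x)|\geq2$.

If $(\beta,e)\neq0$, let $J$ be spanned by $\beta$ and $e$. Then $\beta,\ w(2\beta+2e),\ e$ is a chain. The same construction connects any two non-orthogonal cusps of $N$.

Suppose that $(\beta,e)=0$. Taking for $J$ any plane of signature $(1,1)$ containing $\beta$, we find a cusp $w\in N$ with $(w,\beta)\neq0$. Let $y\in N\cap\beta^\perp$, and let $\lambda\in V$ be its image modulo $\beta$. The isometry $e^\lambda$ preserves $\Lambda$, and fixes $\beta$ and every vector of $\Pi$. Moreover,
\[
(e^\lambda w,e)=(w,e)-(y,e)(w,\beta).
\]
Since $N$ is non-degenerate and $e\notin\QQ\beta$, we can choose $y$ so that this number is non-zero. Then $e^\lambda w$ is a cusp of $N$ which is orthogonal to neither $\beta$ nor $e$, and we connect it to both.
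\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

{\bf Step I:} (Reduction to maximal Picard number.) Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence. By \cite[Theorem 9.2]{Be}, we may scale $\phi$ so that it is an isometry of $\Lambda$. Hence $e:=\phi^{-1}(\beta)$ is a cusp.

The isometry $\phi$ identifies the transcendental lattices $T(X)_\QQ$ and $T(Y)_\QQ$. Rational planes are dense among the positive planes of $T(X)_\RR$. Choose a rational plane $\Pi\subset T(X)_\QQ$ close to the plane spanned by $\mathrm{Re}\,\sigma$ and $\mathrm{Im}\,\sigma$. Let $X_b$ and $Y_b$ be the small deformations with periods in $\Pi_\CC$ and $\phi(\Pi)_\CC$. They are projective, since ample classes remain of type $(1,1)$. By part 2 of Proposition \ref{prop-deform}, an equivalence $D^b(X_b)\to D^b(Y_b)$ induces the same operator $\Phi^H$. We may thus assume that the period of $X$ lies in $\Pi_\CC$. The plane $\Pi$ is orthogonal to $\beta$ and $e$.

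{\bf Step II:} (Proof of part 1.) Proposition \ref{prop-chain} provides an equivalence $\Psi:D^b(X)\to D^b(X',B')$ with $\Psi^H=\pm\gamma_k$, where $k\in G_v^+$ and $k(e)=\pm\beta$. The equivalence $\Phi\circ\Psi^{-1}$ is compatible, and its similitude $\phi k^{-1}$ preserves $\QQ\beta$. Theorem \ref{thm-point-twisted} gives
\[
\Phi^H \ = \ \pm\, e^\ell\circ f\circ\gamma_k,
\]
with $\ell\in V$ and $f\in\Mon(S^{[n]})$. By (M2) and (\ref{eq-mon}), all three factors belong to $\pm\gamma(G_v^+)$. Hence $\Phi^H=\pm\gamma_g$ with $g\in G_v^+$. By (\ref{eq-LLV}) we have $g=\pm\phi$ on $\Lambda$, so $g$ matches the periods of the original manifolds $X$ and $Y$.

A contravariant equivalence is the composition of an equivalence with the duality functor. The latter acts by $D$, which is $\pm\gamma$ of the orientation reversing element $-id_U\oplus id$. This completes part 1.

{\bf Step III:} (Proof of parts 2 and 3.) Part 1 gives the inclusion of $\DMon(S^{[n]})$ in $\pm\gamma(G_v^+)$. Conversely, let $g\in G_v^+$ and set $e:=g(\beta)$. As $\Lambda$ has signature $(4,21)$, there is a rational positive plane orthogonal to $\beta$ and $e$. Proposition \ref{prop-chain} gives $k\in G_v^+$ with $\gamma_k\in\DMon(S^{[n]})$ and $kg(\beta)=\pm\beta$. By Lemma \ref{lem-stabilizer}, $\gamma_{kg}$ belongs to $\DMon(S^{[n]})$, and so does $\gamma_g$. The isomorphism for $n\geq3$ follows from the paragraph after the statement of the theorem.

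If $\pm\gamma_g$ fixes $1$ and $\pt$, then $g$ preserves the lines $\QQ\alpha$ and $\QQ\beta$. By Lemma \ref{lem-stabilizer} and (\ref{eq-mon}), our operator is $\pm mon(g_0)$ with $g_0\in\Gamma_v$. The sign is positive because $1$ is fixed. Conversely, every monodromy operator fixes $1$ and $\pt$.
\hfill$\Box$

\section{The orientation character of an arbitrary equivalence}
\label{sec-orientation}

We prove Theorem \ref{thm-orientation}. Let $P\in D^b(X\times Y)$ be the kernel of $\Phi$. In general, a gerbe on $X$ corresponds under $\Phi$ to a non-commutative deformation of $Y$, so the argument of section \ref{sec-point} does not apply. We work instead on $X\times X$, through the equivalence
\begin{equation}
\label{eq-box}
id\boxtimes\Phi \ : \ D^b(X\times X)\longrightarrow D^b(X\times Y),\qquad \OO_\Delta\mapsto P.
\end{equation}
The diagonal deforms along every deformation of $X$. In sections \ref{sec-liftable} and \ref{sec-modifications} we use this to replace $P$ by a sheaf with proportional numerical invariants. In section \ref{sec-sign} we read off the orientation from the positivity of that sheaf.

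\subsection{Liftable objects}
\label{sec-liftable}

Contraction with $\sigma$ identifies $H^1(T_X)$ with $H^{1,1}(X)$. Choose a very general $\xi\in H^1(T_X)$, so that no proper rational subspace of $H^2(X,\CC)$ contains both $\sigma$ and $\xi\ctr\sigma$. Let $\mathcal X$ be a deformation of $X$ over a disk with coordinate $t$, with Kodaira--Spencer class $\xi$. Let $\mathcal Z$ be the fiber square of $\mathcal X$, and let $i:X\times X\hookrightarrow\mathcal Z$ be the central fiber. We also write $\xi$ for the Kodaira--Spencer class of $\mathcal Z$. Given a class $\lambda$ on $X$ or $\mathcal X$, set $\lambda^-:=p_2^*\lambda-p_1^*\lambda$.

Represent $\bar\sigma\in H^2(X,\CC)=H^2(\mathcal X,\CC)$ by a \v{C}ech cocycle $c$ with constant coefficients, and fix a very general $z\in\CC$. Let $\mathcal D$ be the derived category of all $\OO_{\mathcal Z}$-modules twisted by the cocycle $\exp(ztc^-)$. This cocycle equals $1$ on the central fiber. We call $E\in D^b(X\times X)$ {\em liftable} if $E\cong Li^*\E$ for some $\E\in\mathcal D$. No finiteness condition is imposed on $\E$. The sheaf $\OO_\Delta$ is liftable, since the twist is trivial on the diagonal of $\mathcal Z$.

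\begin{lem}
\label{lem-scalar}
Let $E$ be liftable, and let $F$ be the endomorphism of $H^*(X,\QQ)$ induced by $v(E)$. There is a number $\nu(E)$, additive in $v(E)$, such that
\[
F(u)\equiv\nu(E)\,u \pmod{SH(X)^\perp}
\]
for all $u\in H^{4n-2}(X,\QQ)\oplus H^{4n}(X,\QQ)$.
\end{lem}

\begin{proof}
The twisting cocycle is constant along the fibers of $\mathcal Z$, so a lifting $\E$ has a relative Atiyah class. Its product with the Kodaira--Spencer class is the obstruction to gluing the locally defined absolute $1$-jet complexes of $\E$. On triple overlaps the gluing fails by $d\log\exp(ztc^-)=zc^-dt$. Restricting to the central fiber, we get
\[
\xi\ctr at(E)=\pm z\bar\sigma^-\cdot id_E .
\]
This is the vanishing of Toda's obstruction class \cite{To}. Multiply by the powers of $at(E)$ and take traces. For a universal non-zero constant $\epsilon$, we obtain
\[
\xi\ctr ch(E) \ = \ \epsilon z\,\bar\sigma^-\cup ch(E).
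\]
There are only countably many rational cohomology classes, and $z$ is very general. Hence both sides vanish.

The classes $\lambda$ with $\lambda^-\cup ch(E)=0$ form a rational subspace of $H^2(X,\CC)$. It contains $\bar\sigma$, and so also $\sigma$. It contains $\xi\ctr\sigma$, because $\xi\ctr$ is a derivation annihilating $ch(E)$. It is therefore the whole of $H^2(X,\CC)$. Thus $F$ commutes with cup product by every class in $H^2(X)$.

It follows that the composition $SH(X)\stackrel{F}{\to}H^*(X,\QQ)\to SH(X)$ with the orthogonal projection is multiplication by a class $\nu(E)+\lambda+\cdots$. Here $\lambda$ is the component of $F(1)$ in $H^2$. It is a rational class of type $(1,1)$. The equality $\xi\ctr ch(E)=0$ gives $\xi\ctr\lambda=0$, so $\lambda$ is orthogonal to $\xi\ctr\sigma$ as well as to $\sigma$. By the choice of $\xi$, we have $\lambda=0$. The lemma follows.
\end{proof}

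We transport the notion of liftability, and the function $\nu$, to $D^b(X\times Y)$ by (\ref{eq-box}). Then $P$ is liftable and $\nu(P)=1$. The operator $\Phi^H$ maps $SH(X)^\perp$ to $SH(Y)^\perp$. So every liftable $E\in D^b(X\times Y)$ satisfies
\begin{equation}
\label{eq-proportional}
\int_{X\times Y}v(E)\,u\,u' \ = \ \nu(E)\int_{X\times Y}v(P)\,u\,u'
\end{equation}
for $u\in H^{\geq 4n-2}(X)$ and $u'\in SH(Y)$. In particular, the rank and the first Chern class of $E$ are $\nu(E)$ times those of $P$.

\subsection{Elementary modifications}
\label{sec-modifications}

We apply Langton's algorithm \cite{Lt} on $\mathcal Z$, but we truncate objects with respect to the abelian category of sheaves on $X\times Y$. Elementary modifications with respect to a non-standard $t$-structure appear in \cite{AP}. Write $\Delta(Q):=2rc_2(Q)-(r-1)c_1(Q)^2$ for a sheaf $Q$ of rank $r$.

\begin{prop}
\label{prop-sheaf}
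There is a liftable coherent sheaf $Q$ on $X\times Y$ with $\nu(Q)\neq0$. If $P$ has non-zero rank, then $Q$ can be chosen torsion free and such that
\[
\Delta(Q)\cdot\omega_1\cdots\omega_{4n-2}\geq0
\]
for all nef divisor classes $\omega_j$.
\end{prop}

\begin{proof}
{\bf Step I:} (The algorithm.) Let $\E_0$ lift $E_0$. Given a lifting $\E_j$ of $E_j$ and an exact triangle $E_j'\to E_j\to E_j''$ of bounded coherent complexes, define $\E_{j+1}$ by the triangle
\[
\E_{j+1}\to\E_j\to i_*E''_j,
\]
and set $E_{j+1}:=Li^*\E_{j+1}$. The central fiber is a divisor with trivial normal bundle, so there is a triangle $E_j''[1]\to Li^*i_*E''_j\to E''_j$. The octahedral axiom yields the triangle
\begin{equation}
\label{eq-swap}
E_j''\to E_{j+1}\to E'_j .
\end{equation}
Thus all $E_j$ are liftable and have the same Chern character. The map $E_{j+1}\to E_j$ factors through $E_j'$. The two compositions
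\[
a_j:E'_{j+1}\to E_{j+1}\to E'_j,\qquad b_j:E''_j\to E_{j+1}\to E''_{j+1}
\]
have isomorphic cones.

{\em If $b_j$ is an isomorphism for all large $j$, then $E'_j$ and $E''_j$ are liftable for large $j$.} Indeed, let $\E'\in\mathcal D$ be the homotopy limit of the $\E_j$. The functor $Li^*$ commutes with homotopy limits, since $i_*Li^*$ is the cone of multiplication by $t$. The tower $(E_j)$ is interlaced with the tower $(E'_j)$, which is eventually constant. Hence $Li^*\E'\cong E'_j$ for large $j$, and the cone of $\E'\to\E_j$ lifts $E_j''$.

{\bf Step II:} (Reduction to a sheaf.) Let $E_0$ be liftable, with $\nu(E_0)\neq0$ and with cohomology sheaves in degrees $[p,q]$, where $p<q$. Take $E_j'':=\mathcal H^q(E_j)[-q]$. By (\ref{eq-swap}), every $E_j$ has cohomology in degrees $[p,q]$, and $b_j$ is a surjection of coherent sheaves. Such a sequence of surjections stabilizes. So $E'_j$ and $E''_j$ are liftable for large $j$. Both have smaller amplitude, and $\nu$ is non-zero on one of them. Starting from $P$, and shifting at the end, we obtain a liftable sheaf $Q$ with $\nu(Q)\neq0$.

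{\bf Step III:} (Torsion.) Assume that $P$, and hence $Q$, has non-zero rank. Start with $E_0:=Q$, and let $E'_j$ be the torsion subsheaf of $E_j$. By (\ref{eq-swap}), the maps $a_j$ and $b_j$ are injective. The degrees of the effective divisors $c_1(E'_j)$ are eventually constant. From then on, the common cokernel of $a_j$ and $b_j$ is supported in codimension at least two. The sheaves $E''_j$ then form an increasing sequence in a fixed reflexive hull, so they stabilize. By Step I, we may replace $Q$ by a torsion free liftable sheaf of the same rank.

{\bf Step IV:} (Stability.) Fix ample divisors $\omega_0,\dots,\omega_{4n-2}$, and define the slope $\mu$ by their product. Start with $E_0:=Q$. As long as $E_j$ is unstable, let $E'_j$ be its maximal destabilizing subsheaf. Every $E_j$ is torsion free.

Suppose that the process does not stop. By (\ref{eq-swap}), we have $\mu(E'_{j+1})\leq\mu(E'_j)$, with equality only if $a_j$ is injective. These slopes exceed $\mu(Q)$ and have bounded denominators. So the slopes, and then the ranks, of the $E'_j$ are eventually constant. From then on, $a_j$ and $b_j$ are injective, with cokernel supported in codimension at least two. As in Step III, the $b_j$ are eventually isomorphisms. Hence $E'_j$ is liftable for large $j$. By (\ref{eq-proportional}) it has the same slope as $Q$, a contradiction.

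Some $E_j$ is therefore semistable. The Bogomolov inequality for a collection of polarizations \cite[Theorem 3.2]{La} states that $\Delta(E_j)\cdot\omega_1\cdots\omega_{4n-2}\geq0$. We have $\Delta(E_j)=\Delta(Q)$, and the inequality extends to nef classes by continuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm-orientation}}
\label{sec-sign}

{\bf Step I:} (A numerical criterion.) Fix very ample classes $h_X$ on $X$ and $h$ on $Y$. Consider the polynomials
\[
a(t):=\int_Ye^{th}\,\Phi^H(\pt),\qquad b(t):=\int_Ye^{th}\,\Phi^H(h_X^{2n-1}),
\]
and set $x_t:=e^{-th}\alpha\in\tH(Y)_\RR$. In $\mathrm{Sym}^n\tH(X)$, the classes $\pt$ and $h_X^{2n-1}$ are multiples of $\beta^n$ and $\beta^{n-1}h_X$. The two coefficients have the same sign, as one sees by multiplying the second class by $h_X$. Since $\Phi^H$ restricts to a multiple of $\mathrm{Sym}^n\phi$, the polynomial $a(t)$ is a non-zero multiple of $(x_t,\phi\beta)^n$, and
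\begin{equation}
\label{eq-ratio}
\frac{b(t)}{a(t)} \ = \ \kappa\,\frac{(x_t,\phi h_X)}{(x_t,\phi\beta)},\qquad \kappa>0.
\end{equation}

The similitude $\phi$ preserves the oriented plane spanned by $\mathrm{Re}\,\sigma$ and $\mathrm{Im}\,\sigma$. We may therefore test the orientation on the positive planes in its orthogonal complement. Call a bivector in this complement {\em non-negative} if it is a limit of bivectors of positively oriented positive planes. Two non-negative bivectors have a non-negative pairing
\[
\langle u\wedge w,u'\wedge w'\rangle:=(u,u')(w,w')-(u,w')(w,u').
\]
The planes $(\alpha-s\beta)\wedge h$, with $s>0$, show that $\alpha\wedge h$ and $h\wedge\beta$ are non-negative. So are $h_X\wedge\beta$ and $\dot x_t\wedge x_t=e^{-th}(\alpha\wedge h)$. Differentiating (\ref{eq-ratio}) gives
\begin{equation}
\label{eq-derivative}
\left(\frac ba\right)' \ = \ \kappa\,
\frac{\langle\dot x_t\wedge x_t,\ \phi h_X\wedge\phi\beta\rangle}{(x_t,\phi\beta)^2}.
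\end{equation}
If $\phi$ reversed the orientation, this derivative would be non-positive. It thus suffices to prove that $b/a$ is strictly increasing for large $t$.

Let $Q$ be the sheaf of Proposition \ref{prop-sheaf}, and set $\nu:=\nu(Q)$. Let $C\subset X$ be a general complete intersection curve of class $h_X^{2n-1}$, and let $x$ be a general point of $C$. Denote by $Q_C$ and $Q_x$ the restrictions of $Q$ to $C\times Y$ and $\{x\}\times Y$. They agree with the derived restrictions. By (\ref{eq-proportional}),
\begin{equation}
\label{eq-Hilbert}
\nu a(t)=\int_Ye^{th}ch(Q_x)\sqrt{td_Y},\qquad
\nu b(t)=\int_{C\times Y}e^{th}ch(Q_C)\sqrt{td_Y}.
\end{equation}
In particular, $d:=\deg a$ is the dimension of the support of $Q_x$, and $\nu a$ has a positive leading coefficient.

{\bf Step II:} (The case $(\phi\beta,\beta)=0$.) We check first that $\deg b=d+1$. By the Hodge index theorem, a non-zero real $(1,1)$-class of non-negative square is not orthogonal to an ample class. If $\phi\beta\in\QQ\beta$, apply this to the component of $\phi h_X$ in $H^2(Y)$. The numerator and the denominator in (\ref{eq-ratio}) then have degrees $1$ and $0$. Otherwise, apply it to the components of $\phi^{-1}\beta$ in $H^2(X)$ and of $\phi\beta$ in $H^2(Y)$, which are isotropic. The degrees are then $2$ and $1$.

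The components of the support of $Q_C$ which dominate $C$ have dimension at most $d+1$. On the other components $h$ is ample. If one of them had dimension greater than $d+1$, then (\ref{eq-Hilbert}) would give $\deg b>d+1$. So the support of $Q_C$ has dimension $d+1$. The leading coefficient of $\nu b$ is the degree of $h^{d+1}/(d+1)!$ on an effective cycle, and $h$ is nef on $C\times Y$. This coefficient is therefore positive. Hence the rational function $b/a$ tends to $+\infty$, and is strictly increasing for large $t$.

{\bf Step III:} (The case $(\phi\beta,\beta)\neq0$.) Here $d=2n$, so $P$ has non-zero rank and $Q$ has positive rank $r$. Substitute
\[
ch(Q)=r\,e^{c_1(Q)/r}\left(1-\frac{\Delta(Q)}{2r^2}+\cdots\right)
\]
in (\ref{eq-Hilbert}). We obtain
\[
\frac{b(t)}{a(t)}=\rho_0-\frac{\rho_1}t+O(t^{-2}),\qquad
\rho_1=\frac{n\,\Delta(Q)\cdot h_X^{2n-1}h^{2n-1}}{r^2\int_Yh^{2n}} .
\]
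Proposition \ref{prop-sheaf} gives $\rho_1\geq0$. It remains to see that $\rho_1\neq0$.

The coefficient of $t^2$ in $\dot x_t\wedge x_t$ is a positive multiple of $h\wedge\beta$. By (\ref{eq-derivative}), $\rho_1$ is a non-zero multiple of $\langle h\wedge\beta,\phi h_X\wedge\phi\beta\rangle$. Add a multiple of $\beta$ to $h$, and a multiple of $\phi\beta$ to $\phi h_X$, so as to obtain vectors $h'$ and $h''$ orthogonal to both $\beta$ and $\phi\beta$. The above pairing equals $(h',h'')(\beta,\phi\beta)$. The vectors $h'$ and $h''$ have positive squares. They lie in the orthogonal complement of $\mathrm{Re}\,\sigma$, $\mathrm{Im}\,\sigma$, $\beta$ and $\phi\beta$, which is non-degenerate with exactly one positive direction. Hence $(h',h'')\neq0$. Thus $\rho_1>0$, and $b/a$ is strictly increasing for large $t$.
\hfill$\Box$

\begin{thebibliography}{MSYZ}

\bibitem[AP]{AP} D. Abramovich, A. Polishchuk: {\em Sheaves of $t$-structures and valuative criteria for stable complexes.} J. Reine Angew. Math. 590 (2006).

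\bibitem[Be]{Be} T. Beckmann: {\em Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure.} Compos. Math. 159 (2023); arXiv:2103.13382.

\bibitem[BSW]{BSW} J.-M. Bismut, S. Shen, Z. Wei: {\em Coherent sheaves, superconnections, and Riemann--Roch--Grothendieck.} Progr. Math. 347, Birkh\"auser, 2023.

\bibitem[Bl]{Bl} J. Block: {\em Duality and equivalence of module categories in noncommutative geometry.} CRM Proc. Lecture Notes 50 (2010).

\bibitem[Br]{Br} T. Bridgeland: {\em Equivalences of triangulated categories and Fourier--Mukai transforms.} Bull. London Math. Soc. 31 (1999).

\bibitem[BF]{BF} R.-O. Buchweitz, H. Flenner: {\em A semiregularity map for modules and applications to deformations.} Compos. Math. 137 (2003).

\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`i, P. Stellari: {\em Derived equivalences of K3 surfaces and orientation.} Duke Math. J. 149 (2009).

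\bibitem[HS]{HS} D. Huybrechts, P. Stellari: {\em Equivalences of twisted K3 surfaces.} Math. Ann. 332 (2005).

\bibitem[KK]{KK} G. Kapustka, M. Kapustka: {\em Constructions of derived equivalent hyper-K\"ahler fourfolds.} arXiv:2312.14543.

\bibitem[La]{La} A. Langer: {\em Semistable sheaves in positive characteristic.} Ann. of Math. 159 (2004).

\bibitem[Lt]{Lt} S. Langton: {\em Valuative criteria for families of vector bundles on algebraic varieties.} Ann. of Math. 101 (1975).

\bibitem[LL]{LL} E. Looijenga, V. Lunts: {\em A Lie algebra attached to a projective variety.} Invent. Math. 129 (1997).

\bibitem[Ma1]{M1} E. Markman: {\em On the monodromy of moduli spaces of sheaves on K3 surfaces.} J. Algebraic Geom. 17 (2008).

\bibitem[Ma2]{M2} E. Markman: {\em On the monodromy of moduli spaces of sheaves on K3 surfaces II.} arXiv:math/0305043.

\bibitem[Ma3]{M3} E. Markman: {\em Integral constraints on the monodromy group of the hyperk\"ahler resolution of a symmetric product of a K3 surface.} Internat. J. Math. 21 (2010).

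\bibitem[Ma4]{M4} E. Markman: {\em A survey of Torelli and monodromy results for holomorphic-symplectic varieties.} Springer Proc. Math. 8 (2011).

\bibitem[Ma5]{M5} E. Markman: {\em On the existence of universal families of marked irreducible holomorphic symplectic manifolds.} Kyoto J. Math. 61 (2021).

\bibitem[Ma6]{M6} E. Markman: {\em Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic.} Compos. Math. 160 (2024); arXiv:2204.00516.

\bibitem[MSYZ]{MSYZ} D. Maulik, J. Shen, Q. Yin, R. Zhang: {\em The $D$-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles.} arXiv:2408.14775.

\bibitem[Ni]{Ni} V. Nikulin: {\em Integral symmetric bilinear forms and some of their applications.} Math. USSR Izv. 14 (1980).

\bibitem[Ob]{Ob} G. Oberdieck: {\em Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces.} SIGMA 18 (2022), 076.

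\bibitem[Pe]{Pe} A. Perry: {\em The semiregularity theorem for equivariant noncommutative varieties.} arXiv:2604.00511.

\bibitem[Pl]{Pl} D. Ploog: {\em Equivariant autoequivalences for finite group actions.} Adv. Math. 216 (2007).

\bibitem[Pr]{Pr} J. Pridham: {\em Semiregularity as a consequence of Goodwillie's theorem.} Forum Math. Sigma 12 (2024).

\bibitem[Q]{Q} D. Quillen: {\em Superconnections and the Chern character.} Topology 24 (1985).

\bibitem[Re]{Re} E. Reinecke: {\em Autoequivalences of twisted K3 surfaces.} Compos. Math. 155 (2019).

\bibitem[Ta]{Ta} L. Taelman: {\em Derived equivalences of hyperk\"ahler varieties.} Geom. Topol. 27 (2023); arXiv:1906.08081.

\bibitem[To]{To} Y. Toda: {\em Deformations and Fourier--Mukai transforms.} J. Differential Geom. 81 (2009).

\bibitem[V]{V} M. Verbitsky: {\em Cohomology of compact hyperk\"ahler manifolds and its applications.} Geom. Funct. Anal. 6 (1996).

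\end{thebibliography}
\end{document}
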